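\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Wick}{\mathrm{Wick}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{A sum of squares theorem for symmetric systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend H\"ormander's hypoellipticity theorem to operators $\sum X_j^*X_j+X_0$ in which the $X_j$ are first order systems with Hermitian matrix coefficients. These matrices need not commute, and their eigenvalues may cross in any way. For analytic coefficients, we give a geometric condition which is necessary and sufficient for stable subellipticity. For smooth coefficients, we give a sufficient condition of finite type which contains the bracket condition. We also prove optimal subelliptic resolvent estimates for accretive semiclassical systems without Dencker's approximation property.
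\end{abstract}

\maketitle

\section{Introduction}

For scalar equations, it is well understood when a degenerate diffusion and a transport term combine to regularize in all directions. By H\"ormander's theorem~\cite{H67}, a sum of squares of real vector fields with a drift is subelliptic when the iterated brackets of the fields span the tangent space. For analytic fields, this condition fails exactly when they are all tangent to a submanifold of positive codimension \cite{Na}, \cite{Der}.

For systems, the corresponding problem is open. The commutator of two first order systems is in general of order two, so that it is not even clear what should replace the bracket condition. N.~Dencker pointed out the lack of general results on subellipticity for systems in~\cite{D1}. He treated systems whose bicharacteristics are all parallel at a characteristic point, and left the general case aside. More recently, V.~Banica and N.~Burq~\cite{BB} described the general picture of hypoellipticity for systems as unclear, and gave examples and counterexamples.

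We consider here the operators
\begin{equation}\label{L}
L=\sum_{j=1}^JX_j^*X_j+X_0,\qquad X_j=\sum_{k=1}^nA_{j,k}(x)\partial_{x_k}+C_j(x),
\end{equation}
where $A_{j,k}=A_{j,k}^*$ and $C_j$ are $N\times N$ matrices with entries in $C_b^\infty(\rr^n)$. We write $\rho=(x,\xi)$ and
$$a_j(\rho)=\sum_kA_{j,k}(x)\xi_k,\qquad H_{a}=\partial_\xi a\cdot\partial_x-\partial_xa\cdot\partial_\xi,$$
so that $H_{a_j}$ is a vector field with Hermitian matrix coefficients.

A \emph{polarization} at $\rho$ is a family $(e,w_1,\dots,w_J)$ of complex $N\times m$ matrices, for some $m\geq1$, such that
\begin{equation}\label{pol}
e\neq0,\qquad a_je=0\quad(1\le j\le J),\qquad a_0e+\sum_{j=1}^Ja_jw_j=0.
\end{equation}
With $\langle z,z'\rangle=\tr(z'^*z)$, it defines the real tangent vectors
\begin{equation}\label{V}
V_j=\langle H_{a_j}e,e\rangle\quad(1\le j\le J),\qquad V_0=\langle H_{a_0}e,e\rangle+2\re\sum_{j=1}^J\langle H_{a_j}w_j,e\rangle.
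\end{equation}
A \emph{trapped manifold} is a nonempty smooth submanifold $Z$ of $T^*\rr^n\setminus0$ carrying a smooth field of polarizations for which $V_0,\dots,V_J$ are tangent to $Z$. It need not be closed or conic, and it may be a point.

A \emph{perturbation} of $L$ is an operator
\begin{equation}\label{pert}
\tilde L=\sum_{j=1}^JY_j^*Y_j+Y_0,\qquad Y_j=X_j\otimes\Id_m+ir_j^w(x,D_x),\quad m\geq1,
\end{equation}
where the Weyl symbols $r_j$ are Hermitian and satisfy, for some $\delta\in(0,1]$,
\begin{equation}\label{class}
r_j,\ \partial_xr_j,\ \langle\xi\rangle\partial_\xi r_j\in S^{1-\delta}_{3/4,1/4}.
\end{equation}
In other words, finitely many copies of the system are coupled by terms which affect neither the principal symbols nor their Hamilton fields. We say that $\tilde L$ is \emph{subelliptic} in an open set $\Omega$ if for each point of $\Omega$ there are a neighborhood $\omega$ and $\eps>0$ such that
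$$\tilde Lu\in H^s_\loc(\omega')\ \Longrightarrow\ u\in H^{s+\eps}_\loc(\omega')$$
for all open sets $\omega'\subset\omega$, all $s\in\rr$ and all $u\in\bigcup_\sigma H^\sigma(\rr^n)$. We say that $L$ is \emph{stably subelliptic} if all its perturbations, including $L$ itself, are subelliptic.

Our main result is the following.

\begin{theorem}\label{main}
Assume that the matrices $A_{j,k}$ are real analytic in $\Omega$. Then $L$ is stably subelliptic in $\Omega$ if and only if $T^*\Omega\setminus0$ contains no trapped manifold. In particular, $L$ is hypoelliptic in $\Omega$ when there is no such manifold, whatever the matrices $C_j$.
\end{theorem}

When $N=1$, this is the bracket condition. Indeed, all the Poisson brackets of the $a_j$ vanish on a trapped manifold. Conversely, the conormal bundle of an integral manifold of positive codimension, minus its zero section, is trapped. Analyticity serves only to pass from the geometric condition to a condition of finite type, defined in Section~\ref{s31}. The latter is sufficient for smooth coefficients (Proposition~\ref{suff}), and it holds for all scalar H\"ormander operators (Proposition~\ref{ex}). Necessity also holds for smooth coefficients.

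The word ``stably'' cannot be removed from the equivalence. The operator
$$\begin{pmatrix}1&0\\0&-1\end{pmatrix}\partial_t-(t^2\partial_x)^2$$
is a direct sum of two H\"ormander operators. Yet each point where $t=\tau=0$ and $\xi\neq0$ is trapped, with $e=(1,1)^T$ and $w_1=0$. Thus a lower order coupling of scalar H\"ormander operators can destroy subellipticity. We do not attempt to classify the operators which are subelliptic in this unstable way, nor to find the best $\eps$ in Theorem~\ref{main}.

Let us compare with earlier work. The theory of maximal hypoellipticity \cite{RS}, \cite{AMY}, \cite{Mo} covers many systems, but it starts from scalar vector fields satisfying the bracket condition, and none are given in (\ref{L}). The results closest to ours are those of Dencker \cite{D1}, \cite{D2}, which extend to systems the estimate of Dencker, Sj\"ostrand and Zworski~\cite{DSZ}. They require an \emph{approximation property}, which reduces the operator to $hD_t\,\Id+iF^w$ with $F\geq0$, so that the transport part is scalar. Theorem~\ref{first} gives the same optimal exponent for an arbitrary Hermitian transport part, and Proposition~\ref{firstan} gives a geometric criterion in that setting.

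The proofs rely on bounded multipliers, a technique used for the Fokker--Planck operator by H\'erau, Sj\"ostrand and Stolk~\cite{HSS}. As in H\'erau and Pravda-Starov~\cite{HP}, we quantize them with Lerner's Wick calculus~\cite{Le}, which needs no gain in the symbolic calculus. Our multipliers are scalar and merely Lipschitz. Averages of Hamilton fields over the kernel of the symbol come from Ivrii's work on the propagation of singularities~\cite{Iv}. Our condition of finite type, and its analysis by induction on the dimension, are modeled on the work of Kohn~\cite{Ko} and Diederich--Forn\ae ss~\cite{DF} on the $\bar\partial$-Neumann problem. We treat first order systems in Section~\ref{s2}, where a single multiplier is enough, and prove Theorem~\ref{main} in Section~\ref{s3}. The notation and the facts needed from Wick calculus are in the appendix (Section~\ref{app}).

We close with three examples, whose coefficients are understood to be truncated outside a bounded set. The first is the kinetic system
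\begin{equation}\label{kin}
\partial_t+\sum_kA_k(t,x,v)\partial_{x_k}-\Delta_v,\qquad A_k=A_k^*,
\end{equation}
which governs the mean of a wave in a medium driven by a Brownian parameter $v$. We shall see that it is hypoelliptic if $\det(\tau+\sum A_k\xi_k)$ never vanishes to infinite order in $v$ for $(\tau,\xi)\neq0$.

The second is $\sum X_j^*X_j$, with $X_j=\partial_{x_j}+A_j(x)\partial_y$ for $1\le j\le n-1$ and $A_j$ Hermitian and analytic. A trapped manifold would project onto an open set of values of $x$. The operator is therefore hypoelliptic unless the $A_j(x)$ have a common eigenvector at each point of an open set.

The third has a conical crossing in its drift:
$$\partial_t+v\cdot\partial_x+\begin{pmatrix}x_1&x_2\\x_2&-x_1\end{pmatrix}\partial_y-\Delta_v,\qquad x,v\in\rr^2.$$
Let $\zeta$ be dual to $y$. On a trapped manifold, the fields $\partial_{v_j}$ are tangent and $(\tau+v\cdot\xi)^2=\zeta^2|x|^2$. Hence $\xi=0$ and $\zeta\neq0$. The $x$-component of $V_0$ is $|e|^2v$, so that $x\neq0$ at some point. At this point, the $\xi$-component of $V_0$ is $\pm|e|^2\zeta x/|x|\neq0$, a contradiction. This operator is thus hypoelliptic.

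\section{Optimal subelliptic estimates for first order systems}\label{s2}

Let $a=a^*$ and $b=b^*\geq0$ be $N\times N$ matrices with entries in $C_b^\infty(\rr^{2n})$. We consider
\begin{equation}\label{P}
P=(ia+b)^w(x,hD_x)+O(h),
\end{equation}
where the remainder is measured in operator norm on $L^2$. From now on, $c^w$ without arguments denotes the semiclassical Weyl quantization.

Let $\mathcal D_N$ be the set of nonnegative $N\times N$ matrices with trace one. A \emph{ray} of duration $T$ consists of a measurable map $\mu:[0,T]\to\mathcal D_N$ and a Lipschitz curve $\gamma$ such that
$$\dot\gamma(s)=\tr\big(\mu(s)H_a(\gamma(s))\big)\quad\text{a.e.}$$
Its \emph{cost} is
$$\int_0^T\tr\big(\mu(s)G(\gamma(s))\big)ds,\qquad G=a^2+b.$$
We denote by $\mathcal C(T)$ the infimum of the costs of all rays of duration $T$.

\begin{theorem}\label{first}
Assume that $\mathcal C(T)\geq c_0T^{k+1}$ for small $T$, where $c_0,k>0$. Then $P$ is invertible for small $h$, and
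$$\|P^{-1}\|\le Ch^{-k/(k+1)}.$$
\end{theorem}

For $N=1$, the rays are the integral curves of $H_a$. The hypothesis then holds if $|ia+b|$ is bounded below at infinity and, at each zero of $ia+b$, one of the $H_a^jb$ with $j\le k$ is nonzero. We recover the exponent of~\cite{DSZ}, which is optimal, as the model $ihD_t+t^k$ with $k$ even shows. After truncating $\tau$, the hypothesis also holds for Dencker's normal form, under his assumption that the set of $t$ where the lowest eigenvalue of $F$ is at most $\eta$ has measure $O(\eta^{1/k})$.

The proof consists of two lemmas. In the first, it is essential that no derivative of the multiplier occurs on the right-hand side.

\begin{lemma}\label{l21}
Set $E(u)=\|Pu\|\|u\|+h\|u\|^2$. For all real bounded Lipschitz functions $q$,
$$(G^\Wick u,u)\lesssim E(u),\qquad h\big|\big((H_aq)^\Wick u,u\big)\big|\lesssim\|q\|_\infty E(u).$$
\end{lemma}

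\begin{proof}
Let $W$ be the wave packet transform. By (\ref{W1}), $P=ia^w+b^\Wick+O(h)$. Taking the real part of $(Pu,u)$ gives
$$\|b^{1/2}Wu\|^2=(b^\Wick u,u)\lesssim E(u).$$
Since $P$ is bounded and $\|b^\Wick u\|\lesssim\|b^{1/2}Wu\|$, we get $\|a^wu\|^2\lesssim E(u)$. The first estimate follows, because $(a^2)^\Wick=(a^w)^2+O(h)$.

Assume now that $\|q\|_\infty=1$ and let $Q=q^\Wick$. By (\ref{W2}),
$$h\big|\big((H_aq)^\Wick u,u\big)\big|\lesssim|(a^wu,Qu)|+h\|u\|^2\lesssim E(u)+\|b^{1/2}Wu\|\,\|b^{1/2}WQu\|.$$
For a fixed vector $z$, the function $\langle b(\cdot)z,z\rangle$ is nonnegative and has second derivatives $O(|z|^2)$. Its square root is thus Lipschitz:
$$|b(\rho)^{1/2}z|\le|b(\rho')^{1/2}z|+C|\rho-\rho'||z|.$$
We use this with $z=Wu(\rho')$ in the identity $WQu=WW^*(qWu)$. The kernel of $WW^*$ is scalar and satisfies (\ref{ker}), so Young's inequality gives
$$\|b^{1/2}WQu\|\lesssim\|b^{1/2}Wu\|+h^{1/2}\|u\|\lesssim E(u)^{1/2}.\qedhere$$
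\end{proof}

The multiplier is the value function of an optimal stopping problem.

\begin{lemma}\label{l22}
If $\mathcal C(T)\geq h$, there is a Lipschitz function $q$ with $-1\le q\le0$ such that
$$H_aq+h^{-1}G\geq T^{-1}\Id\quad\text{a.e.}$$
\end{lemma}

\begin{proof}
Define
$$q(\rho)=\inf\int_0^S\Big(h^{-1}\tr\big(\mu(s)G(\gamma(s))\big)-T^{-1}\Big)ds,$$
where the infimum is over all rays starting at $\rho$, of any duration $S\geq0$. The integral over any interval of length $T$ is nonnegative. We may therefore restrict to $S\le T$, and $-1\le q\le0$. For fixed $\mu$ and $S\le T$, Gronwall's lemma shows that the integral is Lipschitz in $\rho$, with a constant independent of $\mu$ and $S$. Hence $q$ is Lipschitz.

Let $\gamma$ be the ray starting at $\rho$ with a constant $\mu\in\mathcal D_N$. Concatenation of rays gives
$$q(\rho)\le\int_0^S\Big(h^{-1}\tr\big(\mu G(\gamma(s))\big)-T^{-1}\Big)ds+q(\gamma(S)).$$
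If $q$ is differentiable at $\rho$, we divide by $S$ and let $S\to0$. We obtain $\tr\big(\mu(H_aq+h^{-1}G)\big)\geq T^{-1}$ at $\rho$ for all $\mu\in\mathcal D_N$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{first}]
Take $T=(h/c_0)^{1/(k+1)}$. The two lemmas and the positivity of the Wick quantization give
$$hT^{-1}\|u\|^2\le\big((hH_aq+G)^\Wick u,u\big)\lesssim\|Pu\|\|u\|+h\|u\|^2.$$
Since $T\to0$, the last term can be absorbed, and $h^{k/(k+1)}\|u\|\lesssim\|Pu\|$. The rays of $P^*$ are those of $P$ run backwards, so that $P^*$ satisfies the same estimate.
\end{proof}

\section{Hypoelliptic estimates for sums of squares of symmetric systems}\label{s3}

We regard $u$ and $-X_1u,\dots,-X_Ju$ as independent unknowns. This leads to the following Hermitian block matrices of size $M=(J+1)N$:
\begin{equation}\label{data}
\A_0=\begin{pmatrix}a_0&a_1&\cdots&a_J\\a_1&0&\cdots&0\\ \vdots&\vdots&&\vdots\\a_J&0&\cdots&0\end{pmatrix},\qquad
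\begin{aligned}\A_j&=\mathrm{diag}(a_j,0,\dots,0),\quad j\geq1,\\ \Pi&=\mathrm{diag}(\Id,0,\dots,0),\\ G&=\A_0^2.\end{aligned}
\end{equation}
For the column $U=(e,w_1,\dots,w_J)$, the conditions (\ref{pol}) and the definitions (\ref{V}) become
\begin{equation}\label{abs}
\Pi U\neq0,\qquad GU=0,\qquad V_j=\langle H_{\A_j}U,U\rangle.
\end{equation}

\subsection{First estimates for data of finite type}\label{s31}

In this subsection, the \emph{data} are arbitrary smooth Hermitian $M\times M$ matrices $G\geq0,\A_0,\dots,\A_J$ on an open set $\mathcal O\subset\rr^{2n}$, together with a constant orthogonal projection $\Pi$ such that
\begin{equation}\label{block}
(\Id-\Pi)\A_j(\Id-\Pi)=0,\qquad 0\le j\le J.
\end{equation}
Trapped manifolds are defined by means of (\ref{abs}). For real $C^2$ functions $f=(f_1,\dots,f_l)$ and a nonnegative matrix $\mu$, we set
$$D_f(\rho,\mu)=|f(\rho)|\tr(\Pi\mu)+\tr(G(\rho)\mu)+\sum_{j,i}\big|\tr\big(\mu H_{\A_j}f_i(\rho)\big)\big|.$$

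Fix $\rho_0\in\mathcal O$. We define an increasing sequence of sets $I_k$ of germs of real $C^2$ functions at $\rho_0$. Let $I_0=\{0\}$. A germ $g$ belongs to $I_{k+1}$ if there are $f_1,\dots,f_l\in I_k$, $\nu\geq1$ and $C>0$ such that
\begin{equation}\label{step}
\big(|g(\rho)|\tr(\Pi\mu)\big)^\nu\le CD_f(\rho,\mu)
\end{equation}
for all $\rho$ near $\rho_0$ and all $\mu\in\mathcal D_M$. The data are \emph{of finite type} at $\rho_0$ if $1\in I_k$ for some $k$.

Fix $\delta,C_0>0$. A pair $(h,F)$, with $0<h\le1$ and $F\in L^2(\mathcal O,\cc^{M\times m})$, is \emph{admissible} if $\|F\|\le1$ and
\begin{gather}
\int\langle GF,F\rangle\le C_0h^\delta,\label{alpha}\\
\Big|\int\langle(H_{\A_j}q)F,F\rangle\Big|\le C_0\big(\|q\|_\infty+h^\delta\|\nabla q\|_\infty\big),\label{beta}
\end{gather}
for all $j$ and all real Lipschitz functions $q$ with compact support in $\mathcal O$.

\begin{proposition}\label{mass}
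If the data are of finite type at $\rho_0$, there are a neighborhood $\mathcal O_0$ of $\rho_0$ and $\theta,C>0$ such that all admissible pairs satisfy
$$\int_{\mathcal O_0}|\Pi F|^2\le Ch^\theta.$$
\end{proposition}

The following lemma takes the place of the commutator estimate of the scalar theory.

\begin{lemma}\label{l32}
Let $B\Subset\mathcal O$ be a ball, let $f$ be a real $C^2$ function near $\overline B$, and let $0<\theta\le\delta$. Assume that $\int_B|f||\Pi F|^2\lesssim h^\theta$ for all admissible pairs. Then, for all such pairs and all $\chi\in C_0^\infty(B,[0,1])$,
$$\Big|\int\chi\langle(H_{\A_j}f)F,F\rangle\Big|\lesssim h^{\theta/3}(1+\|\nabla\chi\|_\infty).$$
\end{lemma}

\begin{proof}
For $0<\eta\le1$, we use the multiplier $q=\chi\eta\arctan(f/\eta)$. It satisfies $\|q\|_\infty\lesssim\eta$ and $\|\nabla q\|_\infty\lesssim1+\|\nabla\chi\|_\infty$, and
$$\chi H_{\A_j}f=H_{\A_j}q-\eta\arctan(f/\eta)H_{\A_j}\chi+\chi\frac{f^2}{\eta^2+f^2}H_{\A_j}f.$$
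By (\ref{beta}), the first two terms contribute at most $C(\eta+h^\delta)(1+\|\nabla\chi\|_\infty)$. By (\ref{block}), we have $|\langle(H_{\A_j}f)F,F\rangle|\lesssim|\Pi F||F|$. Since $f^2/(\eta^2+f^2)\le(|f|/\eta)^{1/2}$, the third term contributes at most
$$C\Big(\eta^{-1}\int_B|f||\Pi F|^2\Big)^{1/2}\lesssim(h^\theta/\eta)^{1/2}.$$
We choose $\eta=h^{\theta/3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mass}]
We show by induction on $k$ that each $g\in I_k$ satisfies $\int_B|g||\Pi F|^2\lesssim h^\theta$, for some ball $B$ centered at $\rho_0$ and some $\theta\in(0,\delta]$. This is trivial for $k=0$. Assume that it holds for $f_1,\dots,f_l$ with the same $B$ and $\theta$, and that $g$ satisfies (\ref{step}) in $B$. Let $B'$ be the concentric ball of half the radius. We may assume that $h$ is small.

Set $s=h^{\theta/(6n+6)}$. Choose $O(s^{-2n})$ smooth functions $\chi_\alpha\geq0$, supported in balls $B(\rho_\alpha,s)\subset B$, with $|\nabla\chi_\alpha|\lesssim s^{-1}$, whose sum is at most one and equals one on $B'$. Define
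$$\mu_\alpha=\int\chi_\alpha FF^*\geq0,\qquad\text{so that}\quad\sum_\alpha\tr\mu_\alpha\le1.$$
The functions $f$, $G$ and $H_{\A_j}f$ are Lipschitz. Replacing their values at $\rho_\alpha$ by their values at the point of integration produces an error $O(s\tr\mu_\alpha)$. The induction hypothesis, (\ref{alpha}) and Lemma~\ref{l32} thus give
$$\sum_\alpha D_f(\rho_\alpha,\mu_\alpha)\lesssim s+h^\theta+s^{-2n-1}h^{\theta/3}\lesssim s.$$
Since $D_f$ is homogeneous of degree one in $\mu$, (\ref{step}) and H\"older's inequality yield
\begin{align*}
\int_{B'}|g||\Pi F|^2&\lesssim s+\sum_\alpha|g(\rho_\alpha)|\tr(\Pi\mu_\alpha)\\
&\lesssim s+\sum_\alpha(\tr\mu_\alpha)^{1-1/\nu}D_f(\rho_\alpha,\mu_\alpha)^{1/\nu}\lesssim s^{1/\nu}.
\end{align*}
This completes the induction, and the proposition is the case $g=1$.
\end{proof}

\subsection{Analytic data}

\begin{proposition}\label{an}
If the data are real analytic in a neighborhood of $\rho_0$ which contains no trapped manifold, then they are of finite type at $\rho_0$.
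\end{proposition}

Subanalytic will mean globally subanalytic. We use the following standard facts, for which we refer to \cite{BM} and \cite[Section~4]{DM}.
\begin{enumerate}
\item Sets defined from subanalytic ones by first order formulas are subanalytic. Taking the closure preserves the dimension.
\item Subanalytic sets have finite analytic stratifications, on whose strata a given subanalytic map may be assumed analytic. A subanalytic family of nonempty sets has a subanalytic selection.
\item Every closed subanalytic set is the zero set of a subanalytic $C^2$ function.
\item (\L ojasiewicz inequality.) If $g_1,g_2$ are continuous and subanalytic on a compact set and $g_1=0$ wherever $g_2=0$, then $|g_1|^\nu\le C|g_2|$ for some integer $\nu\geq1$.
\end{enumerate}

\begin{lemma}\label{l34}
Let $Z\subset\rr^{2n}$ be compact and subanalytic, of dimension $d\geq0$, and let $Z^\circ$ be the union of the $d$-dimensional strata of a stratification of $Z$. There is a subanalytic $C^2$ map $f$ with $f^{-1}(0)=Z$ and $\ker df=TZ^\circ$ on $Z^\circ$.
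\end{lemma}

\begin{proof}
Let $\phi=\mathrm{dist}(\cdot,Z)^2$. Let $O$ be the set of points, in a large open ball, near which $\phi$ is $C^3$. This set is open and subanalytic. It contains $Z^\circ$, which is a smooth manifold and is open in $Z$. Take a subanalytic $C^2$ function $\chi$ whose zero set is the complement of $O$.

The function $|\chi|/(1+\sum_{|\alpha|\le3}|\partial^\alpha\phi|)$, extended by zero, is continuous and has the same zeros as $\chi$. The \L ojasiewicz inequality on $\overline O$ gives $|\partial^\alpha\phi|\lesssim|\chi|^{-\nu}$ in $O$ for $|\alpha|\le3$. The functions $f_i=\chi^{\nu+3}\partial_i\phi$, $1\le i\le2n$, extended by zero, are therefore $C^2$. They vanish on $Z$, where $\phi$ is minimal. On $Z^\circ$, the Hessian of $\phi$ is twice the projection onto the normal space. It remains to add a subanalytic $C^2$ function $f_0$ with zero set $Z$.
\end{proof}

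\begin{proof}[Proof of Proposition~\ref{an}]
Let $\overline B$ be a small closed ball centered at $\rho_0$. We construct compact subanalytic sets $Z_k\subset\overline B$, with $\dim Z_k\le2n-k$, such that the germ at $\rho_0$ of every subanalytic $C^2$ function vanishing on $Z_k$ belongs to $I_k$. Then $Z_{2n+1}$ is empty and $1\in I_{2n+1}$.

We start from $Z_0=\overline B$. If $Z_k$ is empty, we take $Z_{k+1}$ empty. Otherwise, let $d=\dim Z_k$ and apply Lemma~\ref{l34} to $Z_k$. The components of the resulting map $f$ belong to $I_k$. Consider the subanalytic set
$$Z'=\big\{\rho\in\overline B:\ \exists U\in\cc^{M\times M},\ \Pi U\neq0,\ D_f(\rho,UU^*)=0\big\}\subset Z_k.$$
Suppose that $\dim Z'=d$. We can then select $U$ analytically on a nonempty open subset of $Z_k^\circ$. There $GU=0$ and $df(V_j)=0$ for all $j$, so that this subset is a trapped manifold. This is excluded.

Hence $Z_{k+1}=\overline{Z'}$ has dimension less than $d$. Let $g$ be a subanalytic $C^2$ function vanishing on it. On the compact set $\overline B\times\mathcal D_M$, the function $|g|\tr(\Pi\mu)$ vanishes wherever $D_f$ does. The \L ojasiewicz inequality gives (\ref{step}), so that $g\in I_{k+1}$.
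\end{proof}

\subsection{Subellipticity for operators of finite type}

\begin{proposition}\label{suff}
Let $L$ have smooth coefficients. If the data \emph{(\ref{data})} are of finite type at every point of $T^*\Omega\setminus0$, then $L$ is stably subelliptic in $\Omega$.
\end{proposition}

We fix a perturbation (\ref{pert}) and begin with an a priori estimate.

\begin{lemma}\label{l36}
Under the assumption of Proposition~\ref{suff}, for each compact set $K\subset\Omega$ there is $\eps>0$ such that, for all $u,w_1,\dots,w_J\in C_0^\infty(K)$,
$$\|u\|_{H^\eps}\lesssim\|u\|+\sum_{j=1}^J\big(\|Y_ju\|+\|w_j\|\big)+\Big\|Y_0u+\sum_{j=1}^JY_jw_j\Big\|.$$
\end{lemma}

\begin{proof}
We may assume that the right-hand side equals one. Let $\psi,\psi_1\in C_0^\infty(\rr^n\setminus0,[0,1])$, where $\psi$ generates a dyadic partition of unity and $\psi_1=1$ near $\supp\psi$. Set
$$r_{j,h}(x,\xi)=h\psi_1(\xi)r_j(x,\xi/h).$$
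By (\ref{class}), both $r_{j,h}$ and $\nabla r_{j,h}$ belong to $h^\delta S_{1/4}$, and the commutators $[Y_j,\psi(hD)]$ are uniformly bounded on $L^2$. Hence, in operator norm,
$$(\psi_1a_j+r_{j,h})^w\psi(hD)=-ih\psi(hD)Y_j+O(h).$$
Let $\mathcal R_j$ be the matrices obtained from $\A_j$ by replacing each $a_i$ by $r_{i,h}$. The function $U_h=\psi(hD)(u,w_1,\dots,w_J)$ satisfies
\begin{equation}\label{quasi}
\|U_h\|\le1,\qquad\|(\psi_1\A_j+\mathcal R_j)^wU_h\|\lesssim h,\quad0\le j\le J.
\end{equation}

We claim that $(h,WU_h)$ is admissible on the interior $\mathcal O$ of $\{\psi_1(\xi)=1\}$. Indeed, by (\ref{W1}) and (\ref{quasi}),
$$\int|\psi_1\A_0WU_h|^2=\|(\psi_1\A_0)^wU_h\|^2+O(h)\lesssim h^\delta,$$
which gives (\ref{alpha}). The operators in (\ref{quasi}) are selfadjoint, so that
$$h^{-1}\big|\big([(\psi_1\A_j+\mathcal R_j)^w,q^\Wick]U_h,U_h\big)\big|\lesssim\|q\|_\infty.$$
Together with (\ref{W2}) and (\ref{W3}), this gives (\ref{beta}).

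Let $u_h=\psi(hD)u$. By Proposition~\ref{mass} and compactness, the integral of $|Wu_h|^2$ over some neighborhood of $K\times\supp\psi$ is $O(h^\theta)$, with $0<\theta\le1$. Take a nonnegative $g\in C_b^\infty$ which equals one outside this neighborhood and vanishes near $K\times\supp\psi$. Then
$$\int g|Wu_h|^2=(g^wu_h,u_h)+O(h)=O(h).$$
Thus $\|u_h\|\lesssim h^{\theta/2}$. Summing over dyadic values of $h$ proves the lemma for $\eps<\theta/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{suff}]
Let $\omega\Subset\Omega$, and let $\eps\le3/4$ be given by Lemma~\ref{l36} with $K=\overline\omega$. All local spaces below refer to an open set $\omega'\subset\omega$ on which $\tilde Lu\in H^s_\loc$.

We use the selfadjoint scalar smoothing operators
$$S=\chi\langle D\rangle^t\psi_0(\eta D)\chi,\qquad0<\eta\le1,$$
where $\chi\in C_0^\infty(\omega')$ and $\psi_0\in C_0^\infty(\rr^n)$ are real and $\psi_0=1$ near zero. Uniformly in $\eta$, the operator $[Y_j,S]$ has order $t$ by (\ref{class}), the operator $[[Y_j,S],S]$ has order $2t-3/4$, and both are smoothing away from $\supp\chi$.

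For some $\sigma\le s$, we have
\begin{equation}\label{boot}
u,\ Y_1u,\dots,Y_Ju\in H^\sigma_\loc.
\end{equation}
Set $w_j=-Y_ju$. Since $Y_j+Y_j^*$ is the multiplication by a smooth matrix,
$$Y_0u+\sum_{j\geq1}Y_jw_j=\tilde Lu-\sum_{j\geq1}(Y_j+Y_j^*)Y_ju\in H^\sigma_\loc.$$
We apply Lemma~\ref{l36} to $Su$ and $Sw_j$ with $t=\sigma$, and let $\eta\to0$. This shows that $u\in H^{\sigma+\eps}_\loc$.

Next take $t=\min(\sigma+\eps,s)$. From $Y_jS^2=S^2Y_j+2S[Y_j,S]+[[Y_j,S],S]$, we obtain
\begin{multline*}
\re(S\tilde Lu,Su)=\re(SY_0u,Su)\\+\sum_{j\geq1}\Big(\|SY_ju\|^2+2\re(SY_ju,[Y_j,S]u)+\re(Y_ju,[[Y_j,S],S]u)\Big).
\end{multline*}
The left-hand side and $\|[Y_j,S]u\|$ are bounded uniformly in $\eta$. So is $\re(SY_0u,Su)$, because $Y_0+Y_0^*$ is bounded. So is the last term, because $u\in H^t_\loc$ and $Y_ju\in H^{t-3/4}_\loc$. It follows that $\|SY_ju\|$ is bounded, and (\ref{boot}) holds with $t$ in place of $\sigma$. After finitely many steps we reach $\sigma=s$, and then $u\in H^{s+\eps}_\loc$.
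\end{proof}

\subsection{Quasimodes on a trapped manifold}

\begin{proposition}\label{nec}
Let $L$ have smooth coefficients. If $T^*\Omega\setminus0$ contains a trapped manifold, then some perturbation of $L$, with $\delta=1/8$, is not subelliptic in $\Omega$.
\end{proposition}

\subsubsection{Normal form}
Let $Z$ be trapped, with polarization $U$. Differentiating $\A_jU=0$ along $Z$ and pairing with $U$, we find that $\langle d\A_j\,U,U\rangle$ vanishes on $TZ$. The tangent vectors $V_j$ thus lie in the kernel of the restriction of the symplectic form to $Z$. On an open subset where this kernel has constant rank, it is integrable. Replacing $Z$ by a piece of a leaf, we may assume that $Z$ is isotropic, of dimension $d$.

By \cite[Theorem~21.2.4]{H3}, there are local symplectic coordinates $(t,y;\tau,\eta)$, with $t\in\rr^d$, in which
$$Z=\{\tau=0,\ \zeta=0\},\qquad\zeta=(y,\eta)=(\zeta_1,\dots,\zeta_p),\quad p=2(n-d).$$
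We regard $e$ and $w_j$ as functions of $t$ with values in the Hilbert space $\mathcal E=\cc^{N\times m}$. From now on, $z^*$ denotes the linear form $\langle\cdot,z\rangle$ on $\mathcal E$. We normalize so that $|e|=1$, and replace $w_j$ by $w_j-\langle w_j,e\rangle e$. This preserves (\ref{pol}), and changes $V_0$ by a real combination of the other $V_j$.

For $0\le l,j\le J$, set $z_{00}=e$, $z_{0j}=w_j$ if $j\geq1$, and $z_{lj}=\delta_{lj}e$ if $l\geq1$. Define the functions of $t$
$$\beta_{lk}=\sum_j(\partial_{\zeta_k}a_j)|_Z\,z_{lj}.$$
Then
\begin{equation}\label{rel}
\sum_ja_j|_Z\,z_{lj}=0,\qquad\langle z_{lj},e\rangle=\delta_{lj},\qquad\sum_j\langle z_{lj},\beta_{jk}\rangle=0.
\end{equation}
Indeed, the last sum equals $\langle(\partial_{\zeta_k}\A_l)U,U\rangle$, which vanishes because $V_l$ is tangent to $Z$.

\subsubsection{States concentrated on $Z$}
Let $\mathcal F_h$ be a unitary operator quantizing the change of coordinates \cite[Theorem~11.5]{Zw}. Thus, for $c\in S_0$, the symbol of $\mathcal F_h^*c^w\mathcal F_h$ is in $S_0$, and in the chart it equals the expression of $c$ in the new coordinates, modulo $hS_0$.

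Fix a small $t_0>0$ and let $Z_1=Z\cap\{|t|\le t_0\}$. We denote by $\M$ the space of scalar or vector valued families
$$\mathcal F_h\big[h^{-(n-d)/4}\Phi_h(t,h^{-1/2}y)\big],$$
where $\Phi_h$ is bounded in the Schwartz space and its Schwartz seminorms on $\{|t|\geq t_1\}$ are $O(h^\infty)$ for each $t_1>t_0$. For $c\in S_0$, we have $c^w\M\subset\M$, and
\begin{equation}\label{states}
\begin{aligned}
c^w\M&\subset h^{1/2}\M&&\text{if $c=0$ on $Z$ near $Z_1$},\\
c^w\M&\subset h\M&&\text{if $c=\partial_\zeta c=0$ on $Z$ near $Z_1$}.
\end{aligned}
\end{equation}
To see this, conjugate by $\mathcal F_h$ and rescale $y$. The operator acting on $\Phi_h$ is then the ordinary Weyl quantization of $c(t,h^{1/2}y;h\tau,h^{1/2}\eta)$, up to $h$ times an operator of the same form. It is uniformly continuous on the Schwartz space and pseudolocal in $t$ modulo $O(h^\infty)$. Taylor's formula gives (\ref{states}).

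We multiply $z_{lj}$, $\beta_{lk}$ and $\zeta_k$ by a cutoff function which is supported in the chart and equals one near $Z_1$. We multiply the $a_j$ by a cutoff function equal to one near the support of the first. We keep the same notation, and fix a scalar family $\varphi\in\M$ with $\|\varphi\|=1$.

Let $\Gamma=\big(\chi_0(h^{-1/4}\zeta)\big)^w$, where $\chi_0\in C_0^\infty(\rr^p)$ is real and equals one near zero. We can write $1-\chi_0(s)=\sum\chi_k(s)s_k$ with $\chi_k\in C_b^\infty$. Then
$$1-\Gamma=h^{-1/4}\sum_k\big(\chi_k(h^{-1/4}\zeta)\big)^w\zeta_k^w+O(h^{1/2}),$$
and (\ref{states}) gives
\begin{equation}\label{cut}
\|(1-\Gamma)v\|=O(h^{1/4}),\qquad v\in\M.
\end{equation}

\subsubsection{Construction of the perturbation}
Set $\lambda=h^{1/8}$. To an $\mathcal E$-valued symbol $z$, we associate the $\mathcal E^{1+p}$-valued function
$$[z]=\big(z^w\varphi,\ \lambda^{-1}\zeta_1^wz^w\varphi,\dots,\lambda^{-1}\zeta_p^wz^w\varphi\big).$$
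Its last $p$ components are $O(h^{3/8})$. They serve to cancel the part of the equations which is linear in $\zeta$.

\begin{lemma}\label{l38}
There are Hermitian symbols $r_{j,h}$, supported in a fixed compact subset of $T^*\Omega\setminus0$, such that $r_{j,h},\nabla r_{j,h}\in h^{1/8}S_{1/4}$ and
\begin{equation}\label{goal}
\Big\|\sum_{j=0}^J(a_j+r_{j,h})^w[z_{lj}]\Big\|=O(h),\qquad0\le l\le J.
\end{equation}
\end{lemma}

\begin{proof}
The symbol $c_l=\sum_ja_jz_{lj}-\sum_k\beta_{lk}\zeta_k$ satisfies the second condition in (\ref{states}). Define $g_{lk}$ by
$$g_{lk}^w=\sum_ja_j^w\zeta_k^wz_{lj}^w-\zeta_k^wc_l^w,\qquad\text{so that}\quad g_{lk}-\zeta_k\sum_i\beta_{li}\zeta_i\in hS_0.$$
Both $g_{lk}^w$ and its adjoint map $\M$ into $h\M$, and the symbol of $\Gamma g_{lk}^w$ belongs to $h^{1/2}S_{1/4}$. Set
$$T_{jk}=-\lambda(e\beta_{jk}^*)^w-\lambda^{-1}\Gamma g_{jk}^w(e^*)^w.$$
The symbols of the two terms belong to $h^{1/8}S_0$ and $h^{3/8}S_{1/4}$ respectively. Let $r_{j,h}^w$ be the block operator with entries $T_{jk}$ in position $(k,0)$ and $T_{jk}^*$ in position $(0,k)$, for $1\le k\le p$, and zero elsewhere. Its symbol is Hermitian and satisfies the required bounds. It is $O(h^\infty)$ away from the supports of the cutoff functions, so that we may truncate it there.

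For $k\geq1$, the $k$-th component of the sum in (\ref{goal}) is
$$\lambda^{-1}g_{lk}^w\varphi+\lambda^{-1}\zeta_k^wc_l^w\varphi+\sum_jT_{jk}z_{lj}^w\varphi.$$
The middle term is $O(\lambda^{-1}h^{3/2})$. By (\ref{rel}) and (\ref{states}),
$$\sum_j(e\beta_{jk}^*)^wz_{lj}^w\varphi=O(h),\qquad(e^*)^wz_{lj}^w\varphi=\delta_{lj}\varphi+O(h).$$
The component is thus $\lambda^{-1}(1-\Gamma)g_{lk}^w\varphi+O(h)$, which is $O(h)$ by (\ref{cut}).

The component of index zero is
$$\sum_ja_j^wz_{lj}^w\varphi-\sum_{j,k}(\beta_{jk}e^*)^w\zeta_k^wz_{lj}^w\varphi-\lambda^{-2}\sum_{j,k}e^w(g_{jk}^w)^*\Gamma\zeta_k^wz_{lj}^w\varphi.$$
By (\ref{rel}), the first two sums add up to $c_l^w\varphi+O(h)=O(h)$. In the third one, $\zeta_k^wz_{lj}^w\varphi\in h^{1/2}\M$ and $[(g_{jk}^w)^*,\Gamma]=O(h^{3/4})$. This term is therefore $O(\lambda^{-2}(h^{3/2}+h^{5/4}))=O(h)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nec}]
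Let $h_i=h_0^i$ for $i\geq1$, with $h_0$ so small that the terms of
$$r_j(x,\xi)=\sum_ih_i^{-1}r_{j,h_i}(x,h_i\xi)$$
are supported in well separated annuli. These symbols satisfy (\ref{class}) with $\delta=1/8$, and define a perturbation $\tilde L$.

Take $\chi\in C_0^\infty(\Omega)$ equal to one near the projection of the supports of the cutoff functions. For $h=h_i$, set $u=\chi[e]$ and $\tilde w_j=\chi[w_j]$. These functions are microlocalized where $|\xi|\sim h^{-1}$, and the other terms of $r_j$ act on them as $O(h^\infty)$. By Lemma~\ref{l38},
\begin{equation}\label{bad}
\sum_{j\geq1}\big(\|Y_ju\|+\|\tilde w_j\|\big)+\Big\|Y_0u+\sum_{j\geq1}Y_j\tilde w_j\Big\|=O(1),
\end{equation}
while $\|u\|\to1$ and $\|u\|_{H^{-\eps}}\to0$ for every $\eps>0$.

Choose $\Lambda$ such that $\re(Y_0+\Lambda)\geq1$. For $\kappa>0$, the equation $(\tilde L+\Lambda-\kappa\Delta)v=u$ has a solution in $H^1$, by the Lax--Milgram theorem. A weak limit as $\kappa\to0$ gives a solution of $(\tilde L+\Lambda)v=u$ such that
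$$\mathcal N^2:=\|v\|^2+\sum_{j\geq1}\|Y_jv\|^2\le\re(u,v).$$
In particular, $v$ and $\tilde Lv$ are bounded in $L^2$.

Suppose that $\tilde L$ is subelliptic in $\Omega$. By the closed graph theorem, $v$ is then bounded in $H^\eps$ near $\supp\chi$, for some $\eps>0$. Hence $\mathcal N^2\lesssim\|u\|_{H^{-\eps}}\to0$. On the other hand, (\ref{bad}) gives $Y_0^*u=-\sum_{j\geq1}Y_j^*\tilde w_j+O(1)$ in $L^2$, so that
$$\|u\|^2=\big((\tilde L+\Lambda)v,u\big)=\sum_{j\geq1}(Y_jv,Y_ju-\tilde w_j)+O(\|v\|)=O(\mathcal N).$$
This contradicts $\|u\|\to1$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
If there is no trapped manifold, Proposition~\ref{an} shows that the data (\ref{data}) are of finite type at every point of $T^*\Omega\setminus0$. Then $L$ is stably subelliptic by Proposition~\ref{suff}. The converse is Proposition~\ref{nec}. \qed

\medskip

We conclude with the two further results announced in the introduction.

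\begin{proposition}\label{ex}
The following operators with smooth coefficients are of finite type, and therefore stably subelliptic:
\begin{enumerate}
\item the operators \emph{(\ref{L})} with $N=1$ which satisfy the bracket condition;
\item the operators \emph{(\ref{kin})} such that $v\mapsto\det(\tau+\sum_kA_k(t,x,v)\xi_k)$ has no zero of infinite order when $(\tau,\xi)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases, $a_1,\dots,a_J$ are scalar. Write $\mu=UU^*$ with $U=(e,w_1,\dots,w_J)$ and $|U|=1$. For $j\geq1$, we have $|a_j||e|\le|\A_0U|$. It follows that
$$|\det a_0||e|^2\lesssim|a_0e||e|\lesssim|\A_0U|.$$
Hence $a_1,\dots,a_J$ and $\det a_0$ belong to $I_1$. If $f\in I_k$ is smooth and $j\geq1$, then $|e|^2|H_{a_j}f|\le D_f$, so that $H_{a_j}f\in I_{k+1}$. When $N=1$, we also have $H_{a_0}f\in I_{k+1}$, since
$$|e|^2|H_{a_0}f|\le D_f+2\sum_{j\geq1}|e||H_{a_j}f|\lesssim D_f^{1/2}.$$
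In both cases, the hypothesis thus provides an element of some $I_k$ which does not vanish at $\rho_0$, and then $1\in I_{k+1}$.
\end{proof}

\begin{proposition}\label{firstan}
Let $P$ be as in \emph{(\ref{P})}. Assume that $(ia+b)^{-1}$ is bounded outside a compact set, that $a$ and $b$ are analytic near $\{\det(ia+b)=0\}$, and that no ray of positive duration has zero cost. Then there is $\theta>0$ such that $\|P^{-1}\|\le Ch^{\theta-1}$ for small $h$.
\end{proposition}

\begin{proof}
We use the data $G=a^2+b$, $\A_0=a$ and $\Pi=\Id$. On a trapped manifold, an integral curve of $V_0/|U|^2$ would be a ray of zero cost. By Proposition~\ref{an}, the data are of finite type on the compact set $\{\det(ia+b)=0\}$. Outside any neighborhood of this set, $G$ is bounded below, since $|(ia+b)z|^2\lesssim\langle Gz,z\rangle$.

By Lemma~\ref{l21}, the function $F=(h/E(u))^{1/2}Wu$ is admissible with $\delta=1$. Proposition~\ref{mass} and (\ref{alpha}) give $\|F\|^2\lesssim h^\theta$, that is,
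$$\|u\|^2\lesssim h^{\theta-1}\|Pu\|\|u\|+h^\theta\|u\|^2.$$
We absorb the last term, and argue in the same way for $P^*$.
\end{proof}

\section{Appendix on Wick calculus}\label{app}

For $0\le\nu\le1/2$, let $S_\nu$ be the class of symbols on $\rr^{2n}$ such that $|\partial^\alpha c|\le C_\alpha h^{-\nu|\alpha|}$ for all $\alpha$. Their quantizations $c^w=c^w(x,hD_x)$ are uniformly bounded on $L^2$. In the Weyl composition of two symbols, the remainder after the terms of order less than $k$ is $h^k$ times a bilinear expression in their derivatives of order $k$, which is continuous in $S_{1/2}$. We refer to \cite[Chapter~4]{Zw} for these facts.

The wave packet transform
$$Wu(x,\xi)=(2\pi h)^{-n/2}(\pi h)^{-n/4}\int e^{-|x-x'|^2/2h+i(x-x')\cdot\xi/h}u(x')dx'$$
is an isometry from $L^2(\rr^n)$ into $L^2(\rr^{2n})$, and we let it act on each component. The kernel $\mathcal K$ of $WW^*$ satisfies
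\begin{equation}\label{ker}
|\mathcal K(\rho,\rho')|=(2\pi h)^{-n}e^{-|\rho-\rho'|^2/4h}.
\end{equation}
For a bounded matrix valued function $c$, we set $c^\Wick=W^*cW$. Thus
$$(c^\Wick u,u)=\int\langle c\,Wu,Wu\rangle,\qquad\|c^\Wick\|\le\|c\|_\infty,$$
and $c\geq0$ implies $c^\Wick\geq0$. Moreover $c^\Wick=(c*\mathcal G_h)^w$, where $\mathcal G_h(\rho)=(\pi h)^{-n}e^{-|\rho|^2/h}$; see \cite[Section~2.4]{Le}. Formula (\ref{W2}) below is a form of Lerner's composition formula.

\begin{lemma}
Let $c\in S_0$ and $r$ be matrix valued, with $r,\nabla r\in h^\delta S_{1/4}$, and let $q$ be a scalar bounded Lipschitz function. Then, in operator norm,
\begin{gather}
c^\Wick=c^w+O(h),\label{W1}\\
ih^{-1}[c^w,q^\Wick]=(H_cq)^\Wick+O(\|q\|_\infty),\label{W2}\\
h^{-1}[r^w,q^\Wick]=O(h^\delta\|\nabla q\|_\infty).\label{W3}
\end{gather}
\end{lemma}

\begin{proof}
Since $\mathcal G_h$ is even, $c*\mathcal G_h-c\in hS_0$, which gives (\ref{W1}). The scalar symbol $\tilde q=q*\mathcal G_h$ satisfies $\tilde q\in\|q\|_\infty S_{1/2}$ and $\nabla\tilde q\in\|\nabla q\|_\infty S_{1/2}$. The composition formula with $k=1$ gives (\ref{W3}). With $k=2$, it gives
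$$ih^{-1}[c^w,\tilde q^w]=(H_c\tilde q)^w+O(\|q\|_\infty).$$
Finally, $H_c$ is divergence free, so that an integration by parts yields
$$\big(H_c\tilde q-(H_cq)*\mathcal G_h\big)(\rho)=\int\big(H_c(\rho)-H_c(\rho')\big)\cdot(\nabla\mathcal G_h)(\rho-\rho')\,q(\rho')d\rho'.$$
This symbol belongs to $\|q\|_\infty S_{1/2}$, and (\ref{W2}) follows.
\end{proof}

\end{document}
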